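\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator*{\Res}{Res}

\title{Exact correlation functions for the master solution of the star-triangle relation on hexagonal and other $Z$-invariant lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An exact formula is obtained for all local correlation functions of the Bazhanov-Sergeev model, whose quasi-classical limit gives the equation $Q4$ and the elliptic hex equations. It applies to lattices formed by straight rapidity lines, including the square, triangular and hexagonal lattices. The joint distribution of the spins in a convex domain is the product of the Boltzmann weights in the domain and an explicit sum over partitions. This sum is the five-dimensional instanton partition function of a circular $SU(2)$ quiver, with one node for each line that meets the domain. The formula is proved to all orders in the elliptic nomes, and so determines the Gibbs measure when the nomes are small. In particular, a single spin is distributed exactly according to the single-spin weight of the model.
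\end{abstract}

\section{Introduction}

The star-triangle relation links two kinds of integrable systems. Its solutions define solvable lattice models of statistical mechanics \cite{Baxter}, and their saddle-point equations are consistent difference equations of the type classified by Adler, Bobenko, and Suris \cite{ABS}. The master solution of Bazhanov and Sergeev \cite{BS}, which is equivalent to Spiridonov's elliptic beta integral \cite{Spi}, stands at the top of this correspondence. Its quasi-classical limit leads to $Q4$ and to the five-point equation $A4$. Kels \cite{Kels} used such five-point equations to construct hex equations, which evolve in the hexagonal lattice and are consistent on several polytopes. He asked for a counterpart of this consistency in statistical mechanics, and for its physical meaning on hexagonal lattices.

Little is known about the physical quantities of the master solution. The partition function per site was found in \cite{BS} by the inversion relation method, but no formula for a correlation function appears to have been proposed. For $Z$-invariant models in general, Baxter \cite{BaxZ} argued that a correlation function depends only on the rapidities of the lines that pass between the spins involved. Explicit local formulas of this kind have been proved for free-fermion models \cite{Kenyon,BdTR}. For interacting models with discrete spins there are the methods of corner transfer matrices, difference equations, and vertex operators \cite{Baxter,JMO,JMN,LP}, which were developed under assumptions about the infinite lattice.

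The aim of this paper is to compute all local correlation functions of the master solution, on the hexagonal lattice and on other $Z$-invariant lattices. The spins outside a domain act on the spins inside it through a boundary weight. These weights must agree with each other when the domain is deformed, and so they satisfy an overdetermined system of equations. The system is consistent because of the star-triangle relation, and it is a statistical counterpart of consistency on polytopes. It will be solved here in closed form. The solution is the instanton partition function \cite{Nek} of a five-dimensional gauge theory, whose Coulomb parameters are the boundary spins and whose couplings and masses are the angles between the lines. Such functions are also interpreted as conformal blocks of the deformed Virasoro algebra \cite{AY}, although this will not be used.

Several ideas in the proof come from the study of instanton sums. The relations of Lemma \ref{lem:res} are a form of Zamolodchikov's recursion \cite{Zam}, which was obtained for the pure five-dimensional theory in \cite{Yan}. They are proved here with the identity that underlies Nekrasov's $qq$-characters \cite{Nekqq}. Sending all internal parameters to infinity together follows \cite{CCY}, and the limit is evaluated with a theorem of Carlsson, Nekrasov, and Okounkov \cite{CNO}. The simplest case of Theorem \ref{thm:op} is the $SU(2)$ duality wall identity that Gaiotto and Kim \cite{GK} proposed and checked at low orders. The rescaling of the spin in that theorem is the fiber-base duality of \cite{MPTY}.

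The result is stated in Section \ref{sec:model}. Section \ref{sec:sums} gives two properties that characterise the sums over partitions, and Section \ref{sec:op} studies the integral operator of the star-triangle relation. These are combined in Section \ref{sec:cons} to prove the consistency of the boundary weights and to identify them with those of the infinite lattice.

\section{The lattice model and its correlation functions}\label{sec:model}

\subsection{Boltzmann weights and lattices}

The elliptic nomes will be written as
\begin{equation}
p=\xi\ep,\qquad q=\ep/\xi,\qquad \rho=pq=\ep^2,\qquad M=(1-p)(1-q).
\end{equation}
The Boltzmann weights are positive for small $\ep>0$ when $\xi>0$ or $|\xi|=1$. Define
\begin{equation}
(x)_\infty=\prod_{i,j\ge0}(1-xp^iq^j),\qquad \Gamma(x)=\frac{(\rho/x)_\infty}{(x)_\infty},\qquad \Pi(z)=(\rho z^{\pm2})_\infty ,
\end{equation}
where $\pm$ indicates a product over all choices of signs. A spin is a point $z$ of the unit circle, with $z$ and $z^{-1}$ identified. The edge weight and the single-spin weight are
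\begin{equation}
W_t(z,v)=\Gamma(tz^{\pm1}v^{\pm1}),\qquad
d\sigma(z)=\frac{\kappa}{2\,\Gamma(z^{\pm2})}\frac{dz}{2\pi i z},\qquad \kappa=\prod_{n\ge1}(1-p^n)(1-q^n).
\end{equation}
For $t_1t_2t_3=\ep$ they satisfy the star-triangle relation \cite{Spi,BS}
\begin{equation}
\int\prod_{i=1}^3W_{t_i}(z_i,v)\,d\sigma(v)=\prod_{i=1}^3\Gamma(t_i^2)\prod_{i<j}W_{t_it_j}(z_i,z_j).
\end{equation}

Consider a locally finite family of straight lines with finitely many directions, such that no three lines meet at a point and all complementary regions are bounded. Colour the regions alternately black and white, and place a spin in each black region. A crossing at which the two black regions have angle $\pi\theta$ is an edge between their spins, with weight $W_t$ for $t=\ep^\theta$. Two families of parallel lines give the square lattice. Three families in the kagome arrangement give the hexagonal lattice if the triangles are black, and the triangular lattice otherwise.

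The degrees of these lattices are bounded and $W_t\to1$ as $\ep\to0$, so the standard cluster expansion applies \cite{FV}. For $\ep$ below some $\ep_0>0$ there is a unique Gibbs measure. If $f$ is a symmetric Laurent polynomial in finitely many spins, its expectation $\langle f\rangle$ is a convergent power series in $p$, $q$, and the finitely many values of $t$ and $\rho/t$. Here and below, \emph{symmetric} means invariant under the inversion of each spin. The expectation in a finite volume with fixed boundary spins has the same expansion, up to an order that grows linearly with the distance to the boundary.

\subsection{Sums over partitions}

A \emph{character} is an integer combination $A=\sum n_ww$ of monomials. Let $A(m)=\sum n_ww^m$, $\bar A=A(-1)$, and $\Exp[A]=\prod(1-w)^{-n_w}$. This notation extends to series. For example, $\Exp[x/M]=1/(x)_\infty$, and $\Exp[\mu A]=\exp\sum_{m\ge1}\mu^mA(m)/m$ for a formal variable $\mu$.

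For partitions $\alpha$ and $\beta$, whose boxes $(i,j)$ are numbered from $(0,0)$, let
\begin{equation}
B_\alpha=\sum_{(i,j)\in\alpha}p^iq^j,\qquad N(\alpha,\beta)=\rho B_\beta+\bar B_\alpha-M\bar B_\alpha B_\beta .
\end{equation}
The character $N(\alpha,\beta)$ is a sum of $|\alpha|+|\beta|$ monomials, and $N(\alpha,\alpha)$ does not contain $1$ \cite{NY}. For pairs of partitions $Y=(\lambda,\nu)$ and $Y'=(\lambda',\nu')$ attached to spins $z$ and $z'$, let $|Y|=|\lambda|+|\nu|$ and
\begin{equation}\label{T}
T(Y,Y')=\frac{z'}{z}N(\lambda,\lambda')+\frac{z}{z'}N(\nu,\nu')+zz'N(\nu,\lambda')+\frac1{zz'}N(\lambda,\nu').
\end{equation}
For spins $z_1,\dots,z_k$, with indices taken modulo $k$, define the formal power series in $y_j,\mu_j$
\begin{equation}\label{Z}
\cZ=\prod_{j=1}^k\frac{\Pi(z_j)}{(\mu_jz_j^{\pm1}z_{j+1}^{\pm1})_\infty}
\sum_{Y_1,\dots,Y_k}\ \prod_{j=1}^k y_j^{|Y_j|}\,
\frac{\prod_{w\in T(Y_j,Y_{j+1})}(1-\mu_jw/\rho)}{\prod_{w\in T(Y_j,Y_j)}(1-w)} .
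\end{equation}
It will be regarded as a power series in $\tau_1,\dots,\tau_{2k}$, and also written in terms of \emph{rapidities} $u_a$, $a\in\Z$, where
\begin{equation}\label{tau}
y_j=\rho\tau_{2j}^2,\qquad \mu_j=\ep\tau_{2j+1},\qquad \tau_a=u_a/u_{a-1},\qquad u_{a+2k}=Qu_a .
\end{equation}
Thus $Q=\tau_1\cdots\tau_{2k}$. The \emph{boundary weight} is the normalised series
\begin{equation}
\cG=\cZ\Big/\int\cZ\,\prod_jd\sigma(z_j).
\end{equation}

To keep track of expansions in $\ep$, all calculations will be done over the field $\K$ of series $\sum c_\alpha\ep^\alpha$ with complex coefficients and well-ordered sets of real exponents. This field is complete and algebraically closed for the non-archimedean absolute value $|\ep^\alpha|=e^{-\alpha}$, which is the meaning of $|\cdot|$ from now on. For a Laurent series $F$ in the spins, $\|F\|$ is the largest absolute value of a coefficient, and integrals over the unit circle are constant terms. A series of such terms converges when their norms tend to zero, that is, when only finitely many contribute below any given order in $\ep$.

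It will be assumed that $\xi^2$ is not a root of unity. The coefficients of $\langle f\rangle$ are Laurent polynomials in $\xi$, so the other values follow by continuity.

\subsection{The correlation functions}

Let $\Omega$ be a bounded domain whose boundary is smooth, strictly convex, transversal to the lines, and free of crossings. If $\Omega$ meets $k$ lines, they cut its boundary into $2k$ arcs. Number these counterclockwise so that the even arcs are black, and let $z_j$ be the spin of the region containing the arc $2j$. The same spin may occur more than once.

Let $\pi\phi_a$ be the direction of the half-line that leaves $\Omega$ between the arcs $a$ and $a+1$. It is chosen within $\pi/2$ of the continuously increasing angle of the outward normal, so that
\begin{equation}\label{phi}
\phi_{a+2k}=\phi_a+2,\qquad \phi_a<\phi_b+1\quad\text{for all }a<b.
\end{equation}
Finally, let $W_\Omega$ be the product of the edge weights of all crossings in $\Omega$.

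\begin{thm}\label{thm:main}
Let $k\ge2$. The series $\cG$ converges in $\K$ at $u_a=\ep^{\phi_a}$. For every symmetric Laurent polynomial $f$ in the spins of the regions that meet $\Omega$,
\begin{equation}\label{main}
\langle f\rangle=\frac{\int f\,W_\Omega\,\cG\,\prod d\sigma}{\int W_\Omega\,\cG\,\prod d\sigma},
\end{equation}
where the integrals are taken once over each of these spins.
\end{thm}

Equation \eqref{main} is an identity between expansions in $\ep$. Its right hand side, arranged in powers of $\ep$, therefore converges to the correlation function for real $0<\ep<\ep_0$. Every finite set of spins lies in some $\Omega$, so this determines the Gibbs measure. The simplest case can be summed.

\begin{thm}\label{thm:one}
On each of the above lattices, and for $0<\ep<\ep_0$, every single spin has the distribution
$d\sigma(z)\big/\sum_{n\ge0}\rho^{n(n+1)/2}$.
\end{thm}

As a second example, let $\Omega$ be a small disc around an edge with weight $W_t$. Then $k=2$, $y_1=y_2=\rho t^2$, and $\mu_1=\mu_2=\rho/t$. The prefactor of \eqref{Z} contains the term $2(\rho/t)(z_1+z_1^{-1})(z_2+z_2^{-1})$, which in the cluster expansion comes from the two paths around the faces adjacent to the edge. As a third example, the six spins around a face of the regular hexagonal lattice have the density
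\begin{equation}
\text{const}\times\cG\prod_{j=1}^6W_{\ep^{1/3}}(z_j,z_{j+1}),\qquad y_j=\ep^{4/3},\quad\mu_j=\ep^{5/3}.
\end{equation}

\section{Properties of the sums over partitions}\label{sec:sums}

This section will show that $\cZ$ satisfies certain linear conditions in each spin, and will compute its behaviour for large spins. A function is called \emph{entire} if its Laurent series converges for all nonzero values of the spins. It is of \emph{rational type} if it is symmetric, entire, and equal to $\prod_j\Pi(z_j)$ times a rational function.

\subsection{Resonance conditions}

Call $(w,w')$ a \emph{resonant pair} if $w^2=p^rq^s$ and $w'=wq^{-s}$, with integers $r,s\ge1$. The points $w^{\pm1}$ are the zeros of $\Pi$, and they are simple. The \emph{resonance conditions} for a symmetric function $g$ are
\begin{equation}\label{res}
g(w)=y^{rs}g(w')\quad\text{for all resonant pairs.}
\end{equation}
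By symmetry they then hold for all nonzero integers $r,s$.

For $Y=(\lambda,\nu)$ let
\begin{equation}
K_Y=zB_\lambda+z^{-1}B_\nu,\qquad U_Y=z+z^{-1}-MK_Y,\qquad \omega_Y=\Exp[T(Y,Y)].
\end{equation}
The monomials of $K_Y$ will be identified with the boxes of $Y$. Expanding \eqref{T} gives
\begin{equation}\label{TU}
M\,T(Y,Y')=\rho\bigl((z+z^{-1})(z'+z'^{-1})-\bar U_YU_{Y'}\bigr),
\end{equation}
and hence
\begin{equation}\label{ZU}
\cZ=\sum_{Y_1,\dots,Y_k}\prod_j y_j^{|Y_j|}\,\Pi(z_j)\,\omega_{Y_j}\Exp[\mu_j\bar U_{Y_j}U_{Y_{j+1}}/M].
\end{equation}
Let $\cR$ be the ring of polynomials over $\K$ in the symbols $U(m)$, $m\ne0$. For $f\in\cR$ define
\begin{equation}
b_n(f)=\sum_{|Y|=n}\omega_Yf[U_Y],\qquad g_f(z;y)=\Pi(z)\sum_{n\ge0}y^nb_n(f).
\end{equation}
By \eqref{ZU}, the coefficient in $\cZ$ of any monomial in the $\mu_j$ is a finite sum of products $\prod_jg_{f_j}(z_j;y_j)$.

\begin{lem}\label{lem:res}
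The coefficients of the series $g_f$ are of rational type, and $g_f$ satisfies \eqref{res}.
\end{lem}

\begin{proof}
The symmetry follows by exchanging $\lambda$ and $\nu$. The rest is proved in three steps.

\emph{(i) A recursion that does not involve $z$.} The character $U=U_Y$ is the sum of the addable boxes of $Y$, minus $\rho$ times the sum of the removable boxes. It has rank $2$ and the product of its monomials, with multiplicities, is $1$. Hence
\[
\Phi_U(x):=\Exp[-x\bar U]=x^2\Exp[-U/x].
\]
Let $Y$ be obtained from $Y'$ by adding the box $\chi$, and let $U'=U_{Y'}$. By \eqref{TU}, $T(Y,Y)-T(Y',Y')=\rho\chi\bar U+\chi^{-1}U'$. For generic $z$ this says that
\[
\omega_Y\Res_{x=\rho\chi}\Phi_U(x)\frac{dx}{x}=-\omega_{Y'}\Res_{x=\chi}\frac{x^2}{\Phi_{U'}(x)}\frac{dx}{x}.
\]
Multiply by $(\rho\chi)^df[U]=(\rho\chi)^df[U'-M\chi]$, where $d\in\Z$, and sum over all such pairs with $|Y|=n$. On each side there is then a sum over all residues in $\K^*$, which can be computed from the expansions at $0$ and $\infty$. Therefore
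\begin{equation}\label{ward}
b_n(J_df)=b_{n-1}(D_df),\qquad b_{-1}=0.
\end{equation}
Here $J_d\in\cR$ is the coefficient of $x^{-d}$ in $x^2\Exp[-U/x]-\Exp[-x\bar U]$, and $D_d$ is a linear operator on $\cR$. Neither depends on $z$ or $n$.

\emph{(ii) Effective characters.} Now give $z$ a value $z_0\in\K^*$. All $J_d$ vanish at $U_Y$ if and only if $\Phi_{U_Y}$ is a polynomial, that is, $U_Y=v+v^{-1}$ for some $v$. Call such a character \emph{effective}.

Suppose that $U_Y$ is effective and $Y\ne\emptyset$. Then $MK_Y=z_0+z_0^{-1}-v-v^{-1}\neq0$ in the group ring of $\K^*$. Reducing modulo $p^\Z$, and then modulo $q^\Z$, shows that $v$ is congruent to $z_0^{\pm1}$ in each case. Since $v\neq z_0^{\pm1}$, the two signs are opposite. After inverting $v$ if necessary, $z_0v=p^r$ and $z_0/v=q^s$, so that
\[
z_0^2=p^rq^s,\qquad K_Y=z_0^{-1}(1-p^r)(1-q^s)/M,\qquad |Y|=rs>0 .
\]
By symmetry take $r,s\ge1$. Then $z_0$ does not occur in $K_Y$, so $Y=Y_0:=(\emptyset,\square)$, where $\square$ is the $r\times s$ rectangle. For this pair $(z_0,v)$ is resonant.

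Consider a sequence $(\beta_n)$ of linear functionals on $\cR$ that satisfies \eqref{ward}. Suppose that each $\beta_n$ vanishes on a power of the ideal of a finite set of characters. By the Chinese remainder theorem, $\beta_n$ is a sum of components supported at the individual characters. The first nonzero $\beta_n$ vanishes on the ideal generated by the $J_d$. Its component at a non-effective character is zero, because some $J_d$ is locally invertible there. Thus \emph{if all components at effective characters vanish, then all $\beta_n$ vanish.}

\emph{(iii) Poles and residues.} For each $\ell$, the coefficients of $(z-z_0)^\ell$ in the $b_n$ form such a sequence. Since $b_0$ is regular, there are no poles unless $z_0^{\pm1}=w$ for a resonant pair $(w,w')$. At $z=w$,
\[
T(Y_0,Y_0)=N(\square,\square)+\rho z^{-2}B_\square+z^2\bar B_\square
\]
contains exactly one monomial that becomes $1$, namely $p^rq^sz^{-2}$. So $\omega_{Y_0}$ has a simple pole, and by (ii) all $b_n$ have at most simple poles. Hence $\Pi b_n$ is entire.

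By \eqref{TU}, $\Pi\,\omega_{Y_0}=\Exp[-\rho(\bar U_{Y_0}U_{Y_0}-2)/M]$. The monomial $p^rq^sz^{-2}$ cancels in the argument, which may therefore be specialised at $z=w$. There $U_{Y_0}=w'+w'^{-1}$, so the value is $\Pi(w')$. It follows that the sequence
\[
\beta_n=(\Pi b_n)|_{z=w}-(\Pi b_{n-rs})|_{z=w'}
\]
has no components at effective characters. It vanishes by (ii), and this is \eqref{res}.
\end{proof}

\subsection{Behaviour for large spins}

For a function $g$ of rational type, let $\As g$ be the expansion of $g/\prod_j\Pi(z_j)$ in powers of $z_1^{-1},\dots,z_k^{-1}$. This is applied to power series coefficient by coefficient. The \emph{degree} of a monomial means its total degree in the spins. With $\zeta_l=u_{2l}u_{2l+1}z_{l+1}/z_l$ for $l\in\Z$, define
\begin{equation}\label{E}
\begin{gathered}
\Lambda=\Exp\Bigl[\frac1M\sum_{l=1}^k\mu_lz_lz_{l+1}\Bigr],\\
E=\Exp\Bigl[\frac1M\sum_{l=1}^k\Bigl(\ep\zeta_l\sum_{b\le2l}u_b^{-2}+\frac{\ep}{\zeta_l}\sum_{b>2l}u_b^2-(1+\rho)\sum_{i<l}\frac{\zeta_l}{\zeta_i}\Bigr)\Bigr].
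\end{gathered}
\end{equation}
Both are power series in the $\tau_a$.

\begin{lem}\label{lem:as}
There is a series $c$, independent of the spins and with constant term $1$, such that $G=\cZ/c$ satisfies
\begin{equation}\label{as}
\As G=\Lambda\,(E+\text{terms of negative degree}).
\end{equation}
Each monomial of $c$ has equal total degrees in the even and in the odd $\tau_a$.
\end{lem}

\begin{proof}
Up to terms of negative degree, the prefactor of \eqref{Z} contributes $\Lambda$ times $\Exp[\sum_l\mu_l(z_l/z_{l+1}+z_{l+1}/z_l)/M]$.

In the sum, the last term of \eqref{T} contributes $1$ at leading order, and the third term contributes a monomial. The product of the monomials of $N(\alpha,\beta)$ is $\rho^{|\beta|}d_\beta/d_\alpha$, where $d_\alpha$ is the product of those of $B_\alpha$. These factors cancel between the numerators and denominators. So the leading term has degree zero, and it factorises into a sum over the $\lambda_j$ and a sum over the $\nu_j$. Both are of the form \eqref{U1} in Appendix \ref{app}, with respectively
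\[
(x_j,m_j)=\Bigl(\frac{y_j\mu_{j-1}z_{j-1}}{\rho z_j},\frac{\mu_jz_{j+1}}{z_j}\Bigr),\qquad
(x_j,m_j)=\Bigl(\frac{y_j\mu_jz_{j+1}}{\rho z_j},\frac{\mu_jz_j}{z_{j+1}}\Bigr).
\]
In both cases $X=Q^2$. The quantities $C_{il}$ in \eqref{U1} are respectively
\[
\frac{\ep u_{2l}^2}{\zeta_{i-1}}+\frac{\ep\zeta_l}{u_{2i-2}^2}-\frac{\zeta_l}{\zeta_{i-1}}-\frac{\rho u_{2l}^2}{u_{2i-2}^2},\qquad
\frac{\ep u_{2l+1}^2}{\zeta_{i-1}}+\frac{\ep\zeta_l}{u_{2i-1}^2}-\frac{\rho\zeta_l}{\zeta_{i-1}}-\frac{u_{2l+1}^2}{u_{2i-1}^2}.
\]
The first three terms of each combine with the prefactor to give $E$. The last terms, together with the factors that depend only on $X$, form $c$.
\end{proof}

\section{The integral operator of the star-triangle relation}\label{sec:op}

Integrating over a spin that is attached by one edge gives the operator
\begin{equation}
(S_tg)(z)=\frac1{\Gamma(t^2)}\int W_t(z,v)\,g(v)\,d\sigma(v),\qquad |\ep|<|t|<1 .
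\end{equation}
This section will show that $S_t$ acts in a simple way on solutions of \eqref{res}.

For a meromorphic function $F$ of one variable, let $\|F\|_A$ be the Gauss norm on the circle $|z|=e^A$. It is multiplicative and continuous in $A$. The constant terms of $F$ on two circles without poles differ by the sum of the residues of $F\,dz/z$ between them. In particular, the sum of the residues on one circle is bounded by $\|F\|_A$. For $A\ge0$,
\begin{equation}
L(A):=\log\|\Pi\|_A=\sum_{r,s\ge1}\max(2A-r-s,0)=\tfrac43A^3-2A^2+O(A+1).
\end{equation}
For $|y|<1$, let $\cF(y)$ be the space of symmetric entire functions $g$ that satisfy \eqref{res} and $\log\|g/\Pi\|_A\le O(A)$ as $A\to\infty$.

\begin{lem}\label{lem:F}
For $g\in\cF(y)$, the function $g/\Pi$ has an asymptotic expansion $\As g$ in powers of $z^{-1}$, with respect to the norms $\|\cdot\|_A$. If $\As g$ contains only negative powers of $z$, then $g=0$. The series $g_f(z;y)$ converges for $|y|<1$ to an element of $\cF(y)$, whose asymptotic expansion may be computed term by term.
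\end{lem}

\begin{proof}
Use the coordinate $X=z+z^{-1}$, and write $X_w$ for its value at $w$. Because $\xi^2$ is not a root of unity, a zero $X_w$ of $\Pi$ satisfies $|X_w-X|=\max(|X_w|,|X|)$ whenever $X$ is another zero, or is the value at the second point of any resonant pair. Since $L(n/2)=n(n-1)(n-2)/6$ for integers $n\ge0$,
\[
k_w:=\frac{\Pi(w')}{X_w\,(d\Pi/dX)(w)}\quad\text{satisfies}\quad
\log|k_w|=L\bigl(\tfrac{|r-s|}2\bigr)-L\bigl(\tfrac{r+s}2\bigr)\le-(r+s-2)^2 .
\]
Write the residue of $g/\Pi$ at $X_w$ as $\gamma_wX_w$. Then \eqref{res} says that $\gamma_w=y^{rs}k_w(g/\Pi)(w')$, so $\gamma_w$ decays faster than any power of $|X_w|$. An entire function of polynomial growth is a polynomial. Hence, for a polynomial $h$,
\begin{equation}\label{ML}
\frac g\Pi=h(X)+\sum_w\frac{\gamma_wX_w}{X-X_w},\qquad
\gamma_w=y^{rs}k_w\Bigl(h(X_{w'})+\sum_v\frac{\gamma_vX_v}{X_{w'}-X_v}\Bigr).
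\end{equation}
Expanding the first sum in $X^{-1}$ gives $\As g$, and its nonnegative powers determine $h$.

On bounded sequences, the linear part of the second equation has norm at most $|y|<1$. So for each $h$ there is exactly one solution. It is a convergent power series in $y$, with uniform rapid decay in $w$, and it defines an element of $\cF(y)$.

By Lemma \ref{lem:res}, $g_f$ is the formal solution of \eqref{ML} for some $h$ that depends on $y$. Since $b_n(f)=O(z^{d-2n})$ with $d$ independent of $n$, this $h$ is a polynomial in $X$ and $y$. The last statement follows.
\end{proof}

\begin{thm}\label{thm:op}
Let $|\ep|<|t|<1$ and $t^4\notin p^\Z q^\Z$. Then $S_t$ maps $\cF(\rho t^2)$ into $\cF(\rho/t^2)$, and
\begin{equation}\label{op}
(\As S_tg)(z)=H_t(z)\,(\As g)(tz),
\end{equation}
where $H_t=1+O(z^{-2})$ is a power series that does not depend on $g$.
\end{thm}

In particular $S_t\,g_1(\cdot\,;\rho t^2)=g_1(\cdot\,;\rho/t^2)$, which is the identity of \cite{GK}.

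\begin{proof}
Let $F(z,v)=W_t(z,v)g(v)/\Gamma(v^{\pm2})$. Call the poles $v=tz^{\pm1}p^iq^j$, with $i,j\ge0$, \emph{inner}, and their inverses \emph{outer}. For a circle without poles, let $I(z)$ be the constant term of $F$ on that circle, plus the residues of $F\,dv/v$ at the inner poles outside it, minus the residues at the outer poles inside it.

This does not depend on the circle. It is meromorphic on every sufficiently thin annulus in $z$, and hence on $\K^*$. It is symmetric, and for $|z|=1$,
\[
S_tg=\frac{\kappa\, I}{2\,\Gamma(t^2)}.
\]

\emph{(i) The function $I$ is entire.} When poles of the same kind collide, the sum of their residues remains analytic. By symmetry it is thus enough to consider a point $z_0$ with $t^2z_0^2p^mq^n=1$, where $m,n\ge0$. There an inner and an outer pole meet at each of the points $v_{ij}=tz_0p^iq^j$, with $0\le i\le m$ and $0\le j\le n$. The singular part of $I$ is
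\[
\frac{\sum_{i,j}c_{ij}}{1-z^2/z_0^2},\qquad c_{ij}=\lim_{z\to z_0}(1-z/z_0)^2F(z,v_{ij}).
\]
Now $v_{ij}^2=p^rq^s$ and $v_{i,n-j}=v_{ij}q^{-s}$, where $r=2i-m$ and $s=2j-n$. If $rs=0$, then $1/\Gamma(v^{\pm2})$ vanishes at $v_{ij}$, and $c_{ij}=0$. Otherwise \eqref{res} and \eqref{ell} give
\[
F(z,v_{ij})=(\rho/t^2)^{rs}\,(\rho t^2)^{rs}\,(-\rho^{-2rs})\,F(z,v_{i,n-j})=-F(z,v_{i,n-j}).
\]
So the $c_{ij}$ cancel in pairs.

\emph{(ii) Resonance conditions.} For a resonant pair, $F(w,v)=(\rho/t^2)^{rs}F(w',v)$ by \eqref{ell}. For both functions the inner poles are those in $twp^\Z q^\Z$, and the outer poles are those in the disjoint set $t^{-1}wp^\Z q^\Z$. Hence $I(w)=(\rho/t^2)^{rs}I(w')$.

\emph{(iii) Growth.} Let $|t|=e^{-\delta}$ and $|z|=e^A$, with $A$ large and $2(A-\delta)\notin\Z$. Take the unit circle in the definition of $I$. By the symmetry in $v$, $I$ is the constant term plus twice the residues at the points $tzp^iq^j$ outside this circle. The product formula gives $\log\|\Gamma\|_C=-(C+1)^3/6+O(|C|+1)$ for all real $C$. So for $0\le A'\le A$,
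\[
\log\|F(z,\cdot)\|_{A'}\le\tfrac43A'^3+2\delta A'^2-2(1-\delta)A^2+O(A).
\]
Apart from $v=tz$, all contributions come from circles with $A'\le A-\delta-1$. For these the bound is at most $L(A)-4A^2+O(A)$.

The pole $v=tz$ contributes to $S_tg$ the term
\[
\frac{\Gamma(z^{-2})}{\Gamma((tz)^{-2})}\,g(tz)=\Pi(z)H_t(z)\frac{g(tz)}{\Pi(tz)},\qquad
H_t(z)=\Exp\Bigl[\frac{(1+\rho)(1-t^{-2})}{Mz^2}\Bigr].
\]
After division by $\Pi$, the remainder is smaller than every power of $z^{-1}$. By continuity in $A$, this proves the growth condition and \eqref{op}.
\end{proof}

\section{Consistency of the boundary weights}\label{sec:cons}

A growing domain changes in two ways. A crossing may enter it, which exchanges two neighbouring rapidities. A new line may also enter it and cut off a \emph{cap}, which inserts two consecutive rapidities $u,\ep u$. This section will show that $G$ is consistent with both moves, and that it converges wherever it is needed.

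\subsection{Exchanging and removing rapidities}

The identities will be proved by applying the following lemma to the difference of their two sides.

\begin{lem}\label{lem:van}
Let $\Delta$ be a formal power series whose coefficients are of rational type. Alternatively, let its coefficients be finite sums of products of an element of $\cF(y)$ in one spin $z_j$, for a fixed $y$, and a function of rational type in the other spins. Suppose that:
\begin{enumerate}
\item for each spin $z_i$ (other than $z_j$) and each resonant pair, $\Delta|_{z_i=w}$ is $\Delta|_{z_i=w'}$ times a series without constant term;
\item $\As\Delta$ is a series with constant term $1$, times a series containing only monomials of negative degree.
\end{enumerate}
Then $\Delta=0$.
\end{lem}

\begin{proof}
Let $\Delta_0$ be a coefficient of lowest order. It vanishes at $z_i=w$, so $\Delta_0/\prod_i\Pi(z_i)$ is a symmetric Laurent polynomial in the $z_i$. The expansion $\As\Delta_0$ has only monomials of negative degree. So the coefficient of a monomial $\prod z_i^{n_i}$ with all $n_i\ge0$ is zero in the first case. In the second case it is an element of $\cF(y)$ whose expansion has only negative powers, and it is zero by Lemma \ref{lem:F}. By symmetry $\Delta_0=0$.
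\end{proof}

Let $s_a$ exchange $u_{a-1}$ and $u_a$, together with their periodic copies. It sends $\tau_a$ to $\tau_a^{-1}$ and $\tau_{a\pm1}$ to $\tau_{a\pm1}\tau_a$. Define
\begin{equation}
R_{2j}(\tau)=S_\tau\ \text{acting on }z_j,\qquad R_{2j+1}(\tau)=\text{multiplication by }W_{\ep/\tau}(z_j,z_{j+1}).
\end{equation}
Regard $G$ as a series in the $\tau_b$ with $b\ne a$. Then each coefficient converges in the norm $\|\cdot\|$ for $|\tau_a|<|\ep|^{-1}$. This follows from Lemma \ref{lem:F} for even $a$, and from \eqref{Z} for odd $a$.

\begin{thm}\label{thm:ex}
Let $k\ge2$, and write $G_k$ for the series $G$ with $k$ spins.
\begin{enumerate}
\item[(a)] For $|\ep|<|\tau_a|<1$, as series in the other variables,
\begin{equation}\label{ex}
G(s_a\tau)=R_a(\tau_a)\,G(\tau).
\end{equation}
\item[(b)] If $u_{2j+1}=\ep u_{2j}$ and $z_{j+1}=z_j$, then $G_k$ is $G_{k-1}$, with these two rapidities removed, times a series that is independent of the spins.
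\end{enumerate}
\end{thm}

\begin{proof}
\emph{(a) for $a=2j$.} Put $t=\tau_a$. Both sides are analytic in $t$, so it may be assumed that $t^4\notin p^\Z q^\Z$. By Theorem \ref{thm:op}, the coefficients of both sides lie in $\cF(\rho/t^2)$ as functions of $z_j$. Both sides satisfy \eqref{res} in the other spins.

On the monomials $\zeta_l$ and $\mu_lz_lz_{l+1}$, the exchange $s_a$ has the same effect as $z_j\to tz_j$. It does not change the sums over $b$ in \eqref{E}. So it also has the same effect as $z_j\to tz_j$ on $\Lambda$ and $E$. By \eqref{as} and \eqref{op}, Lemma \ref{lem:van} applies to the difference of the two sides.

\emph{(a) for $a=2j+1$.} Put $\tau=\tau_a$, $P(z,z')=(\mu_jz^{\pm1}z'^{\pm1})_\infty$, and $\tilde G=P(z_j,z_{j+1})G$. The claim is that $\tilde G$ is invariant under $s_a$. Its coefficients are polynomials in $\tau$. The resonance conditions in $z_j$ become
\begin{equation}\label{fus}
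\tilde G|_{z_j=w}=y_j^{rs}\psi\,\tilde G|_{z_j=w'},\qquad
\psi=\frac{P(w,z_{j+1})}{P(w',z_{j+1})}=\prod_v(1-\tau vz_{j+1})(1-\tau v/z_{j+1}),
\end{equation}
and similarly in $z_{j+1}$. Here $v$ runs over the $rs$ numbers $\ep p^mq^n/w$, with $0\le m<r$ and $0\le n<s$. This set is closed under inversion, so $y_j^{rs}\psi$ is invariant under $s_a$.

The expansion $\As\tilde G$ is obtained from \eqref{as} by removing the term $l=j$ from $\Lambda$, and the terms $b=2j,2j+1$ with $l=j$ from $E$. What remains of $\Lambda$ and $E$ is invariant under $s_a$, so Lemma \ref{lem:van} applies.

\emph{(b)} Now $\mu_j=\rho$, and $P(z,z)=(\rho)_\infty^2\Pi(z)$. Display only the arguments $z_j,z_{j+1}$, and let $(w,w')$ be a resonant pair. Since $P(w',w)\neq0$ and $P(w',w')\ne0$, the conditions \eqref{fus} give, for $z'$ near $w$,
\[
\tilde G(w,z')=y_j^{rs}P(w,z')\,G(w',z'),\qquad G(w',w)=y_{j+1}^{rs}G(w',w').
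\]
Thus $\tilde G(w,w)=0$, and $\partial_{z'}\tilde G=(y_jy_{j+1})^{rs}G(w',w')\,\partial_{z'}P$ at $(w,w)$. The same holds for the derivative in the first argument. Therefore $G(z,z)=\tilde G(z,z)/P(z,z)$ has coefficients of rational type, and satisfies \eqref{res} with $y=y_jy_{j+1}$. By \eqref{tau}, this is the value of $y$ after the two rapidities are removed.

It remains to compare the expansions. The term $l=j$ of $\Lambda$ is absent from $\As\tilde G$. If $(u,\ep u)$ is a periodic copy of the removed pair, with index $i$, then $\zeta_i=\ep u^2$. For $l\not\equiv j$ this pair contributes $(1+\rho)\zeta_l/\zeta_i$ to the first inner sum of \eqref{E} when $i<l$. It contributes $(1+\rho)\zeta_i/\zeta_l$ to the second when $i>l$. These terms cancel those terms of the third sum in which exactly one index is congruent to $j$. All other terms that involve the removed pair are independent of the spins. So $E$ becomes the series $E$ for $k-1$ spins, times a series independent of the spins, and Lemma \ref{lem:van} applies.
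\end{proof}

\subsection{Convergence}

Let $\pi_j$ be integration over $z_j$ with the weight $\frac12(1-z_j^2)(1-z_j^{-2})$, which is the limit of $d\sigma$ as $\ep\to0$. For $|\ep|<|\tau|<1$, the product formulas give
\begin{equation}\label{Rn}
\|R_{2j}(\tau)-\pi_j\|<1,\qquad \|R_{2j+1}(\tau)-1\|<1,\qquad \|R_a(\tau)\|\le1 .
\end{equation}
Write $G=\sum_mG_m\tau^m$, where $m=(m_1,\dots,m_{2k})$. Note that $G_0=\prod_j\Pi(z_j)$ satisfies $\|G_0-1\|<1$. Since $Q$ is invariant under all $s_a$, Theorem \ref{thm:ex} is unaffected if $G$ is divided by a power series in $Q$ with constant term $1$. This freedom will now be used to arrange that
\begin{equation}\label{norm}
\pi_1\cdots\pi_k\,G_{(n,\dots,n)}=0\quad\text{for all }n\ge1 .
\end{equation}

Write $|u_a|=e^{-\phi_a}$, and call a point \emph{admissible} if $|Q|<1$ and $\phi_a<\phi_b+1$ for all $a<b$. By \eqref{phi}, the points in Theorem \ref{thm:main} are admissible.

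\begin{thm}\label{thm:conv}
Let $k\ge2$. At every admissible point, $G$ converges and $\|G-1\|<1$.
\end{thm}

\begin{proof}
\emph{(i) All $\|G_m\|\le1$.} Fix $a$ and the exponents $m_b$ with $b\neq a$. Let $g(\tau)=\sum_ng_n\tau^n$ be the corresponding coefficient of $G$, and let $d=m_{a-1}+m_{a+1}$. Then \eqref{ex} reads
\begin{equation}\label{line}
\tau^dg(\tau^{-1})=R_a(\tau)g(\tau).
\end{equation}
Let $C=\max_n\|g_n\|$, and suppose $C>0$. Let $n_-$ and $n_+$ be the least and greatest indices at which it is attained. For $|\tau|$ slightly less than $1$, the left side of \eqref{line} has norm $C|\tau|^{d-n_+}$. The right side has norm at most $C|\tau|^{n_-}$. Hence $n_-+n_+\le d$.

Suppose that some $\|G_m\|>1$, and take such an $m$ of least total degree. For each $a$ we then have $n_-\ge m_a$, so $2m_a\le m_{a-1}+m_{a+1}$. Summing over $a$ forces equality throughout. Thus $m=(n,\dots,n)$ with $n\geq1$, and $n_-=n_+=n$ for each $a$. The term $G_m\tau^n$ then dominates in both $g(\tau)$ and $\tau^dg(\tau^{-1})$. By \eqref{line} and \eqref{Rn}, $\|G_m-\pi_jG_m\|<\|G_m\|$ for every $j$. This contradicts \eqref{norm}.

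\emph{(ii) Extension to admissible points.} Call a point \emph{good} if $\|G_m\tau^m\|$ tends to zero and is less than $1$ for all $m\neq0$. This depends only on the $\phi_a$, and it is a convex condition on them. By (i), points with strictly increasing $\phi_a$ are good.

If $\tau$ is good and $|\ep|<|\tau_a|<1$, then $s_a\tau$ is good. Indeed, by \eqref{line} and \eqref{Rn}, for each choice of the $m_b$ the largest term at $s_a\tau$ is no larger than the largest term at $\tau$. When all $m_b=0$, \eqref{Rn} also gives $\|g(\tau_a^{-1})-1\|<1$ in the Gauss norm.

An admissible sequence of distinct $\phi_a$ can be sorted by finitely many exchanges of neighbours with $\phi_{a-1}>\phi_a$. Each exchange preserves admissibility, and has $0<\phi_{a-1}-\phi_a<1$. Reversing the exchanges shows that the original point is good. The admissible set is open, so each of its points is a convex combination of such points.
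\end{proof}

Since $\cG=G/\int G\prod d\sigma$, the series $\cG$ also converges at admissible points. The identities of Theorem \ref{thm:ex} hold at such points, provided that $G_{k-1}$ in (b) has at least two spins. Below, $\propto$ denotes equality up to a nonzero factor that is independent of the spins.

\begin{lem}\label{lem:cap}
Let $k\ge3$. At an admissible point with $u_{2j}=\ep u_{2j-1}$, one has $\int G_k\,d\sigma(z_j)\propto G_{k-1}$, with these two rapidities removed.
\end{lem}

\begin{proof}
Write $(u_{2j-2},u_{2j-1},u_{2j})=(u',u,\ep u)$, and first suppose that $t=\ep u/u'$ satisfies $|\ep|<|t|<1$. The orders $(u,u',\ep u)$ and $(u,\ep u,u')$ are then also admissible. By \eqref{ex},
\[
G(u',u,\ep u)=W_t(z_{j-1},z_j)\,G(u,u',\ep u),\qquad G(u,\ep u,u')=S_t\,G(u,u',\ep u).
\]
So the integral of $G(u',u,\ep u)$ over $z_j$ is $\Gamma(t^2)\,G(u,\ep u,u')$ evaluated at $z_j=z_{j-1}$. The claim follows from Theorem \ref{thm:ex}(b).

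After cross-multiplication, the claim is an identity between power series in the remaining $\tau_a$. It has been shown at all points with certain prescribed absolute values. Hence it holds coefficient by coefficient, and so at all admissible points.
\end{proof}

\subsection{The infinite lattice}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The convergence was proved above. Denote the right hand side of \eqref{main} by $\langle f\rangle_\Omega$. In it, $\cG$ may be replaced by $G$. Enlarge $\Omega$ through strictly convex domains that exhaust the plane, in such a way that the following events happen one at a time.
\begin{enumerate}
\item A crossing enters, and the arc between its two lines is black. A new black region appears, with spin $v$, joined to the spin of the old arc by an edge $W_t$. Here $t$ is the new value of $\tau_a$. The old rapidities are obtained from the new ones by $s_a$. By \eqref{ex}, integration over $v$ gives back the old weight $W_\Omega G$, times $\Gamma(t^2)$.
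\item A crossing enters, and the arc between its two lines is white. There is no new spin. The product $W_\Omega$ gains the factor $W_{\ep/\tau_a}=R_a(\tau_a)$, where $\tau_a$ is the new value. By \eqref{ex}, $W_\Omega G$ is unchanged.
\item A line enters and cuts off a white cap. The two adjacent arcs have the same spin, and Theorem \ref{thm:ex}(b) applies.
\item A line enters and cuts off a black cap. There is a new spin, with no edges inside the domain, and Lemma \ref{lem:cap} applies.
\end{enumerate}
In each case the expectation of $f$ is unchanged. So $\langle f\rangle_\Omega=\langle f\rangle_{\Omega'}$ for arbitrarily large domains $\Omega'$.

Now integrate first over the spins of the regions contained in $\Omega'$. This gives
\[
\langle f\rangle_{\Omega'}=\frac{\int\langle f\rangle_z\,Z(z)\,G(z)\prod d\sigma}{\int Z(z)\,G(z)\prod d\sigma},
\]
where $Z(z)$ and $\langle f\rangle_z$ are the partition function and the expectation in $\Omega'$ with fixed boundary spins $z$. Since $\|Z-1\|<1$ and $\|G-1\|<1$, the denominator has absolute value $1$. Hence
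\[
|\langle f\rangle_{\Omega'}-\langle f\rangle|\le\|\langle f\rangle_z-\langle f\rangle\|.
\]
By the cluster expansion, the right hand side tends to zero as $\Omega'$ grows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Take for $\Omega$ a thin domain around a segment that joins two sides of the black region. Then $k=2$, $W_\Omega=1$, $z_1=z_2=z$, and $\mu_1=\mu_2=\rho$. By Theorem \ref{thm:ex}(b), the boundary weight is proportional, as a series in $y_1,y_2$, to $\cZ$ with $k=1$ and $\mu_1=\rho$. By \eqref{Z} the latter is $(\rho)_\infty^{-2}\sum_Yy^{|Y|}$, which does not depend on $z$. So the distribution is proportional to $d\sigma$. The triple product identity applied to \eqref{meas} gives $\int d\sigma=\sum_{n\geq0}\rho^{n(n+1)/2}$.
\end{proof}

\section{Summary}

The local correlation functions of the master solution have been expressed through one explicit family of sums over partitions. The formula has the same form on the square, triangular, hexagonal, and quasiperiodic lattices, and involves only the directions of the lines that meet the domain. It was obtained by solving the consistency equations for the boundary weights, and it has been proved to all orders in the nomes.

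The following questions remain open.
\begin{itemize}
\item The identification with the Gibbs measure has been proved only for $\ep<\ep_0$. The expansions determine the correlation functions on any larger interval where these are analytic, but the absence of a phase transition has not been shown here.
\item Such an extension would give access to the quasi-classical limit. There the logarithm of $\cG$ should become the action of the exterior boundary value problem for $A4$ and the hex equations. At roots of unity it should also give correlation functions of the discrete spin models contained in the master solution.
\item It is natural to expect that the multicomponent models satisfying the star-star relation are solved in the same way, by sums over $n$-tuples of partitions.
\end{itemize}

\appendix
\section{Elliptic gamma functions and sums over single partitions}\label{app}

Let $\vartheta(x;p)=\prod_{n\ge0}(1-xp^n)(1-p^{n+1}/x)$. Then $\Gamma(px)=\vartheta(x;q)\Gamma(x)$, and
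\begin{equation}\label{meas}
\frac1{\Gamma(z^{\pm2})}=\vartheta(z^2;p)\,\vartheta(z^{-2};q).
\end{equation}
The quasi-periodicity $\vartheta(q^sx;q)=(-x)^{-s}q^{-s(s-1)/2}\vartheta(x;q)$ gives, for all integers $r,s$,
\[
\frac{\Gamma(xp^rq^s)\,\Gamma(x)}{\Gamma(xp^r)\,\Gamma(xq^s)}=(-x)^{-rs}p^{-rs(r-1)/2}q^{-rs(s-1)/2}.
\]
Let $w^2=p^rq^s$ and $w'=wq^{-s}$, with $rs\ne0$. Taking $x=tz^{\pm1}/w$ in this formula, and using the quasi-periodicity in \eqref{meas}, gives
\begin{equation}\label{ell}
W_t(z,w)=(\rho/t^2)^{rs}\,W_t(z,w'),\qquad \frac1{\Gamma(w^{\pm2})}=-\frac{\rho^{-2rs}}{\Gamma(w'^{\pm2})}.
\end{equation}

In the present notation, the theorem of Carlsson, Nekrasov, and Okounkov \cite{CNO} is as follows. Consider the Fock space of operators with $[a_n,a_{-n}]=n/M(n)$ for $n\geq1$. In a suitably normalised basis of modified Macdonald polynomials, the matrix with entries $\Exp[N(\alpha,\alpha)-uN(\alpha,\beta)]$ is the operator
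\[
\exp\Bigl(\sum_{n\ge1}\frac{1-u^n}{n}a_{-n}\Bigr)\,u^{\deg}\,\exp\Bigl(\sum_{n\ge1}\frac{1-\rho^nu^n}{n}a_n\Bigr).
\]
Take the trace of a product of $k$ such operators, with $u=m_j/\rho$, separated by the operators $x_j^{\deg}$. Commuting the exponentials around the trace gives
\begin{equation}\label{U1}
\sum_{\lambda_1,\dots,\lambda_k}\prod_{j=1}^kx_j^{|\lambda_j|}\Exp\Bigl[N(\lambda_j,\lambda_j)-\frac{m_j}{\rho}N(\lambda_j,\lambda_{j+1})\Bigr]
=\Exp\Bigl[\frac X{1-X}+\frac1M\sum_{i=1}^k\sum_{l\ge i}C_{il}\Bigr],
\end{equation}
where all indices are periodic and
\[
X=\prod_{j=1}^k\frac{x_jm_j}{\rho},\qquad
C_{il}=(1-m_{i-1})\Bigl(1-\frac{m_l}{\rho}\Bigr)\prod_{j=i}^lx_j\prod_{j=i}^{l-1}\frac{m_j}{\rho}.
\]

\end{document}
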